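# Stable fluctuations of directed polymers beyond the $L^2$ phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the scaling limit of the fluctuations of the directed polymer partition function, and of its logarithm, in dimension $d\ge3$ for every inverse temperature $\beta$ with $\beta_2\le\beta<\beta_c$. Here $\beta_2$ is the $L^2$ threshold and $\beta_c$ is the critical point. For $\beta>\beta_2$ the limit solves a heat equation driven by a spectrally positive stable noise. At $\beta_2$ it is Gaussian, with a $\sqrt{\log n}$ correction to the scale. This settles conjectures of Junk and of Junk and Nakajima. We also prove that the limiting partition function has an exact power tail throughout weak disorder, including at $\beta_c$.

## 1. Introduction

### The model

Let $d\ge3$. Let $(\omega_v)_{v\in\mathbb Z\times\mathbb Z^d}$ be i.i.d. and non-constant, with $\lambda(\beta)=\log\mathbb Ee^{\beta\omega}<\infty$ for all real $\beta$. For $\beta>0$ put $\eta_v=e^{\beta\omega_v-\lambda(\beta)}$ and $\chi=\operatorname{Var}\eta$. Let $P$ be the transition operator of simple random walk. The discrete stochastic heat equation is

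$$\mu_t(x)=\eta_{t,x}\,P\mu_{t-1}(x).\tag{1}$$

Write $\|\cdot\|$ for the $\ell^1$ norm. If $\mu_0=\mu\in\ell^1_+(\mathbb Z^d)$, then $\|\mu_t\|$ is a nonnegative martingale, with limit $W^\mu$. For $\mu=\delta_0$ this martingale is the normalized partition function $W_t$, with limit $W$. We abbreviate $W^{\delta_x}$ to $W^x$.

*Weak disorder* means $W>0$ almost surely. It holds exactly when $\beta\le\beta_c$ [CY, JL2], and then $W^\mu=\sum_x\mu(x)W^x$. The martingale is bounded in $L^2$ exactly when $\beta<\beta_2$. If $\beta_2$ is finite, then $\beta_2<\beta_c$ (see [JL1] for references). Set

$$p=p(\beta)=\sup\{r\ge1:\ \sup_t\mathbb EW_t^r<\infty\}.$$

### Previous results

For $\beta<\beta_2$, the partition function field and its logarithm have Gaussian (Edwards–Wilkinson) fluctuations. This is due to Lygkonis and Zygouras [LZ] and, in the continuum, to Cosco, Nakajima and Nakashima [CNN], following results for small $\beta$ in [MU, GRZ, DGRZ]. For $\beta\ge\beta_2$ the best results are the following.

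* Junk [J1] found the size of the fluctuations up to a factor $n^{o(1)}$. This was extended to general environments in [JL1].
* Junk and Lacoin [JL1] proved $\mathbb P(W>u)\asymp u^{-p}$.
* Junk and Nakajima [JN] showed that the field and its logarithm have asymptotically equal fluctuations. They assume flat initial data, $p>1+2/d$, and a concentration property of $\omega$.

The exact order of the fluctuations and the existence of a scaling limit are stated as open in [J1, JL1, JN]. A stable limit for $\beta_2<\beta<\beta_c$ is conjectured in [J1, JN]. A Gaussian limit with a logarithmic correction at $\beta_2$ is conjectured in [JN].

### New results

**Theorem 1.** Suppose weak disorder holds at $\beta>0$. For every nonzero $\mu\in\ell^1_+$, the limit $\lim_{u\to\infty}u^p\,\mathbb P(W^\mu>u)$ exists in $(0,\infty)$. In particular $\mathbb P(W>u)\sim c_*u^{-p}$ for some $c_*>0$.

Let $u_0:\mathbb R^d\to(0,\infty)$ be Lipschitz, bounded, and bounded away from zero. Let $u_n(t,x)$ solve (1) with $u_n(0,x)=u_0(x/\sqrt n)$. Put $\mathcal P_t=e^{t\Delta/2d}$, $\bar u(t,\cdot)=\mathcal P_tu_0$, and

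$$N=n^{1+d/2},\qquad a_n=\begin{cases}N^{1/p},&\beta>\beta_2,\\ \sqrt{N\log N},&\beta=\beta_2.\end{cases}$$

For $t>0$ and $f\in C_c(\mathbb R^d)$ define

$$\mathcal X_n(t,f)=\frac1{a_n}\sum_xf(x/\sqrt n)\big(u_n(\lfloor nt\rfloor,x)-\mathbb Eu_n(\lfloor nt\rfloor,x)\big).$$

Define $\mathcal K_n(t,f)$ in the same way with $\log u_n$ in place of $u_n$.

**Theorem 2 (main result).** Let $\beta_2\le\beta<\beta_c$. Set

$$\Psi(\theta)=\begin{cases}\sigma\displaystyle\int_0^\infty(e^{i\theta z}-1-i\theta z)\,pz^{-p-1}dz,&\beta>\beta_2,\\[1mm] -\chi c_*\theta^2/2,&\beta=\beta_2,\end{cases}$$

where $\sigma\in(0,\infty)$ is a constant depending only on $d$, $\beta$ and the law of $\omega$. Let $\mathcal L$ be the space-time Lévy white noise with $\mathbb E\exp(i\int\varphi\,d\mathcal L)=\exp\iint\Psi(\varphi(s,y))\,ds\,dy$. Then, jointly for finitely many pairs $(t,f)$,

$$\mathcal X_n(t,f)\ \Longrightarrow\ \mathcal U(t,f):=\int_0^t\!\!\int_{\mathbb R^d}\mathcal P_{t-s}f(y)\,\bar u(s,y)\,\mathcal L(ds,dy).$$

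Moreover, $\mathcal K_n(t,f)-\mathcal X_n\big(t,f/\bar u(t,\cdot)\big)\to0$ in probability.

Thus $\mathcal K_n$ converges to $\mathcal V=\mathcal U/\bar u$, which solves

$$\partial_t\mathcal V=\tfrac1{2d}\Delta\mathcal V+\tfrac1d\nabla\log\bar u\cdot\nabla\mathcal V+\dot{\mathcal L}.$$

This is the linearized deterministic KPZ equation with Lévy forcing. The noise conjectured in [JN] is labelled by $p/2$. The stability index we obtain is $p$, and $p/2$ is the index of the quadratic variation.

To reach all $\beta<\beta_c$ we need one more fact.

**Theorem 3.** The function $p(\beta)$ is strictly decreasing on the weak disorder phase. Hence $p(\beta)>1+2/d$ for $\beta<\beta_c$.

Junk [J2] proved this for finitely supported $\omega$. A general proof of the second assertion is announced as forthcoming in [JL3].

We do not treat the fluctuation field at $\beta_c$ itself, and the constants $c_*$ and $\sigma$ are not explicit.

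### Method

The starting point is the idea Chatterjee [C] used to prove a law of large numbers for $\beta<\beta_2$. The solution splits into a local random factor, which does not see the initial condition, and an almost deterministic factor.

We make this splitting quantitative in $L^q$ for $q$ just below $p$. It allows us to restart the equation from flat data in each mesoscopic cell, so that the fluctuation field becomes a sum of independent variables. It also linearizes the logarithm.

The tail of one cell is found through a new regeneration estimate, Proposition 6. It says that a solution whose mass becomes large typically first passes close to a fixed profile. The same estimate gives Theorem 1, an infinite-dimensional analogue of Kesten's theorem [K].

## 2. Cited results and notation

We write $\mathbb P_\mu,\mathbb E_\mu$ for the Markov chain (1) started at $\mu$, and $\mathcal F_t$ for the $\sigma$-field of the environment up to time $t$. We set $\|\mu_\infty\|=W^\mu$. On lattice points $|\cdot|$ is the sup norm, and $B_R=\{x:|x|\le R\}$. Constants $c,C$ may change from line to line.

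Call $q$ *admissible* if $1+2/d<q<p\wedge2$. Put $\gamma_q=d(q-1)/2-1$, which is positive for $q>1+2/d$. We use three known facts, all in weak disorder.

**(A)** [JL1, Theorem 2.1, Proposition 2.3, Corollary 2.7]. We have $1+2/d\le p<\infty$ and $\mathbb P(W>u)\asymp\mathbb P(\sup_tW_t>u)\asymp u^{-p}$ as $u\to\infty$. If $\rho_A=\inf\{t:W_t\ge A\}$, then for $r\ge1$ and $A>1$,
$$\mathbb E[W_{\rho_A}^r;\rho_A<\infty]\le C_rA^{r-p}.$$

**(B)** [J1, JL1]. The function $p(\beta)$ is non-increasing, $p(\beta_2)=2$, and $p<2$ for $\beta>\beta_2$. With $g(x)=\sum_{k\ge1}P^{2k}(0,x)$, the condition $\beta>\beta_2$ is equivalent to $\chi g(0)>1$.

**(C)** For admissible $q$ and $t\ge1$, $\ \mathbb E_{\delta_0}\|\mu_t\|_q^q\le Ct^{-1-\gamma_q}$.

For (C), [J2, Theorem 1.1(i)] gives $\mathbb E\mu_t(x)^q\le CP^t(0,x)^q$ when $|x|\le ct$. The other sites contribute an exponentially small amount, by interpolation between the first moment and a moment of order in $(q,p)$. A stronger bound is in [JL3].

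Linearity and convexity extend these bounds to every $\mu\in\ell^1_+$:

$$\mathbb P_\mu\big(\sup_t\|\mu_t\|>u\big)\le C\|\mu\|^pu^{-p},\tag{2}$$

$$\mathbb E_\mu\sum_{t\ge0}\|\mu_t\|_q^q\le C\|\mu\|^q\qquad(q\text{ admissible}).\tag{3}$$

For (2), apply Jensen's inequality to $z\mapsto(z-u/2)_+$. For (3), use Minkowski's inequality.

We also use the von Bahr–Esseen inequality [vBE]: martingale differences satisfy

$$\mathbb E\Big|\sum X_i\Big|^q\le2\sum\mathbb E|X_i|^q\qquad(1\le q\le2).\tag{4}$$

## 3. Regeneration

In Sections 3 and 4 we assume only weak disorder.

**Lemma 4.** There are $\kappa>0$ and $r_0>p$ such that $\tau=\inf\{t\ge0:\|\mu_t\|_\infty\ge\kappa\|\mu_t\|\}$ satisfies

$$\mathbb E_\mu\sup_{t\le\tau}\|\mu_t\|^{r_0}\le C\|\mu\|^{r_0}\qquad(\mu\in\ell^1_+).$$

*Proof.* We may assume $\|\mu\|=1$ and $\tau>0$. Let $S=\tau\wedge n$. We prove bounds uniform in $n\ge1$.

*Case $\beta>\beta_2$.* Take $r_0=2$. Following Carmona and Hu [CH], consider $J(\nu)=\sum_{x,y}\nu(x)g(x-y)\nu(y)$. Direct computation gives

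$$\mathbb E_\nu\|\mu_1\|^2=\|\nu\|^2+\chi\|P\nu\|_2^2,\qquad \mathbb E_\nu J(\mu_1)=J(\nu)+(\chi g(0)-1)\|P\nu\|_2^2.$$

Let $I=\mathbb E\sum_{t<S}\|P\mu_t\|_2^2$, which is finite. Then $\mathbb E\|\mu_S\|^2=1+\chi I$ and $(\chi g(0)-1)I\le\mathbb EJ(\mu_S)$.

Since $g$ vanishes at infinity, $J(\nu)\le\varepsilon\|\nu\|^2+C_\varepsilon\|\nu\|_\infty^2$. For every $K$,

$$\|\mu_S\|_\infty^2\le K^2\kappa^2\|\mu_{S-1}\|^2+\sum_{t<S}\sum_x(P\mu_t(x))^2\eta_{t+1,x}^2\mathbf 1\{\eta_{t+1,x}>K\}.$$

Doob's inequality now gives

$$(\chi g(0)-1)I\le(\varepsilon+4C_\varepsilon K^2\kappa^2)(1+\chi I)+C_\varepsilon\mathbb E[\eta^2;\eta>K]\,I.$$

Choose $\varepsilon$ small, then $K$ large, then $\kappa$ small. We get $I\le C$, and Doob's inequality finishes this case.

*Case $\beta\le\beta_2$.* Now $p\ge2$. Take $r=r_0=p+1$ and an admissible $q$. By the Marcinkiewicz–Zygmund inequality, the increment $\|\mu_{t+1}\|-\|\mu_t\|$ has conditional absolute $k$th moment at most $C_k\|\mu_t\|_2^k$ for $k\ge2$. So for $t<\tau$, Taylor's formula gives

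$$\mathbb E\big[\|\mu_{t+1}\|^r\mid\mathcal F_t\big]-\|\mu_t\|^r\le C\|\mu_t\|^{r-2}\|\mu_t\|_2^2\le C\kappa^{2-q}\|\mu_t\|^{r-q}\|\mu_t\|_q^q.$$

Let $m_t=\max_{s\le t}\|\mu_s\|$ and $m_{-1}=0$. By summation by parts, the Markov property and (3),

$$\mathbb E\sum_{t<S}m_t^{r-q}\|\mu_t\|_q^q\le\mathbb E\sum_{s<S}(m_s^{r-q}-m_{s-1}^{r-q})\sum_{t\ge s}\|\mu_t\|_q^q\le C\,\mathbb Em_S^r.$$

Doob's inequality gives $\mathbb Em_S^r\le C+C\kappa^{2-q}\,\mathbb Em_S^r$. Take $\kappa$ small. ∎

Call $\mu$ *localized* if $\|\mu\|_\infty\ge\kappa\|\mu\|$. Let $\mathcal M$ be the set of nonzero $\mu\in\ell^1_+$ supported on a single parity class. The chain preserves $\mathcal M$. The even and odd parts of a general $\mu$ evolve independently.

Choose $0<b_-<1<b_+$ in the support of $\eta$. Let $V_R=b_+$ on $B_R$ and $V_R=b_-$ elsewhere. Let $A_R=(V_RP)^2$, acting on functions on the even sites.

**Lemma 5.** For large $R$, there are $\Lambda_R\in(1,b_+^2)$ and a probability vector $\phi_R$, positive on the even sites, with $A_R\phi_R=\Lambda_R\phi_R$. We have $\Lambda_R\to b_+^2$ as $R\to\infty$. For fixed $R$, uniformly over $\mu\ge0$ on the even sites with $\|\mu\|\le1$,

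$$\big\|\Lambda_R^{-k}A_R^k\mu-c_R(\mu)\phi_R\big\|\to0\quad(k\to\infty),\qquad\text{where }c_R(\mu)\ge c\,\mu(0).$$

*Proof.* The operator $V_RP$ is self-adjoint on $\ell^2(1/V_R)$ and exchanges the parity classes. Its norm is at most $b_+$ and tends to $b_+$, as one sees by testing on $\mathbf 1_{B_R}$. So $A_R$ is nonnegative definite, with norm $\Lambda_R\to b_+^2$.

Write $A_R=(b_-P)^2+D$, where $D$ has finitely many nonzero entries. The essential spectrum of $A_R$ then lies in $[0,b_-^2]$. The matrix $A_R$ is irreducible with nonnegative entries. By Perron–Frobenius, $\Lambda_R$ is a simple isolated eigenvalue with a positive eigenvector $\phi_R$. Hence $\Lambda_R^{-k}A_R^k$ converges in $\ell^2$ operator norm to the orthogonal projection $\mu\mapsto c_R(\mu)\phi_R$. Positivity of $\phi_R$ gives $c_R(\mu)\ge c\mu(0)$.

Since $D:\ell^2\to\ell^1$ is bounded and $b_-<1<\Lambda_R$, the identity

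$$A_R^k=(b_-P)^{2k}+\sum_{j<k}(b_-P)^{2j}DA_R^{k-1-j}$$

upgrades the convergence to $\ell^1$. In particular $\phi_R\in\ell^1$, and we normalize it. Finally $\Lambda_R=\|A_R\phi_R\|<b_+^2$, because $V_R<b_+$ outside $B_R$. ∎

The chain imitates $A_R$ with positive probability. Precisely, given $k$, $\delta>0$ and $R'\ge R+2k$, there is $c>0$ such that

$$\mathbb P_\mu\big(\|\mu_{2k}-A_R^k\mu'\|\le\delta+2\|\mu-\mu'\|\big)\ge c,\qquad\mu'=\mu\mathbf 1_{B_{R'}},\tag{5}$$

for all $\mu\ge0$ on the even sites with $\|\mu\|\le1$.

To prove (5), condition the weights in $[1,2k]\times B_{R'+2k}$ to be sufficiently close to $V_R$. This event has positive probability. On it, the evolution of $\mu'$ is within $\delta$ of $A_R^k\mu'$. Paths starting outside $B_{R'}$ do not meet $B_R$, so they only meet weights of conditional mean at most $1$. Markov's inequality bounds their total mass by $2\|\mu-\mu'\|$ with conditional probability at least $1/2$.

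Letting $R'\to\infty$ and $\delta\to0$ in (5) shows that

$$\Lambda_R^k\phi_R\text{ lies in the support of the law of }\mu_{2k}\text{ under }\mathbb P_{\phi_R}.\tag{6}$$

Fix a large $R$ and write $\phi=\phi_R$. For $0<\varepsilon<\|\phi\|_\infty/2$, let $U_\varepsilon$ be the set of $\mu\in\mathcal M$ such that $\mu/\|\mu\|$ is within $\ell^1$ distance $\varepsilon$ of a translate of $\phi$. Let $\tau_\varepsilon=\inf\{t\ge0:\mu_t\in U_\varepsilon\}$.

**Proposition 6 (regeneration).** For each such $R$ and $\varepsilon$ there is $r>p$ such that

$$\mathbb E_\mu\sup_{t\le\tau_\varepsilon}\|\mu_t\|^r\le C_\varepsilon\|\mu\|^r\qquad(\mu\in\mathcal M).$$

The proof uses a family of harmonic functions. Put

$$G_s(\mu)=s^{-p}\,\mathbb E(sW^\mu-1)_+\qquad(s>0).$$

Extend $W^\mu$ linearly to signed $\mu$. Then $G_s$ is convex on $\ell^1$, and $0\le G_s(\mu)\le C\|\mu\|^p$ by (2). Consequently

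$$|G_s(\mu)-G_s(\nu)|\le C\|\mu-\nu\|(\|\mu\|+\|\nu\|)^{p-1}.\tag{7}$$

Let $\mathcal H$ be the set of pointwise limit points of $G_s$ on $\ell^1_+$ as $s\to0$. By Arzelà–Ascoli it is nonempty and compact. It is invariant under the scalings $h\mapsto h^z:=z^{-p}h(z\,\cdot)$, $z>0$. Every $h\in\mathcal H$ is convex and translation invariant, and satisfies (7). By (A) and $W^\mu\ge\mu(x)W^x$,

$$c\|\mu\|_\infty^p\le h(\mu)\le C\|\mu\|^p.\tag{8}$$

For any stopping time $S$,

$$G_s(\mu)=\mathbb E_\mu[G_s(\mu_S);S<\infty]+s^{-p}\,\mathbb E_\mu[(sW^\mu-1)_+;S=\infty].$$

Since $(z-1)_+\le z^p$ for $z\ge0$, dominated convergence gives

$$h(\mu)=\mathbb E_\mu[h(\mu_S);S<\infty]\qquad\text{whenever }\mathbb E_\mu\|\mu_S\|^p<\infty.\tag{9}$$

In particular, $h(\mu_t)$ is a nonnegative martingale.

*Proof of Proposition 6.* By Lemma 4, it suffices to treat localized $\mu$. After translating and scaling, $\|\mu\|=1$ and $\mu(0)\ge\kappa$. Since $\Lambda_R>1$, Lemma 5 and (5) provide $k$ and $c>0$, independent of $\mu$, with

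$$\mathbb P_\mu(\mu_{2k}\in U_\varepsilon,\ \|\mu_{2k}\|\ge\|\mu\|)\ge c.$$

Let $S_0=0$, and let $S_{j+1}$ be the first time at or after $S_j+2k$ at which the chain is localized. Lemma 4 gives

$$\mathbb E_\mu\sup_{t\le S_j}\|\mu_t\|^{r_0}\le C^j\|\mu\|^{r_0}.\tag{10}$$

Fix $h\in\mathcal H$. By (8), $h(\nu)\asymp\|\nu\|^p$ on localized states and on $U_\varepsilon$. Hence, for some $\delta>0$,

$$\mathbb E_\mu[h(\mu_{S_1});S_1<\tau_\varepsilon]\le\mathbb E_\mu[h(\mu_{2k});\mu_{2k}\notin U_\varepsilon]\le(1-\delta)h(\mu).$$

Iterating, we find $j$ with $\mathbb E_\mu[\|\mu_{S_j}\|^p;S_j<\tau_\varepsilon]\le\|\mu\|^p/4$ for all localized $\mu\in\mathcal M$. By Hölder's inequality and (10), for $r>p$ close enough to $p$,

$$\mathbb E_\mu[\|\mu_{S_j}\|^r;S_j<\tau_\varepsilon]\le\|\mu\|^r/2.$$

By the strong Markov property and (10), the interval $[S_{ij},S_{(i+1)j}]$ contributes at most $C2^{-i}\|\mu\|^r$ to the required expectation. Sum over $i\ge0$. ∎

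## 4. Proofs of Theorems 1 and 3

**Lemma 7 (comparison).** Let $h\in\mathcal H$ and $m>0$. Let $\tilde h\ge0$ be translation invariant, satisfy (7), and satisfy $\mathbb E_\mu\tilde h(\mu_1)\le\tilde h(\mu)$ on $\mathcal M$. If $\tilde h\ge mh$ on the ray $\{z\phi_R:z>0\}$, then $\tilde h\ge mh$ on $\mathcal M$.

*Proof.* By (7) and (8), $\tilde h\ge(m-C\varepsilon)h$ on $U_\varepsilon$. By Proposition 6, (9) applies to $\tau_\varepsilon$. Thus

$$\tilde h(\mu)\ge\mathbb E_\mu[\tilde h(\mu_{\tau_\varepsilon});\tau_\varepsilon<\infty]\ge(m-C\varepsilon)h(\mu).$$

Let $\varepsilon\to0$. ∎

*Proof of Theorem 1.* **Step 1: homogeneity.** We use a maximum principle of Choquet–Deny type. Write $\Lambda=\Lambda_R$. Let

$$m=\min_{h\in\mathcal H}h^\Lambda(\phi)/h(\phi),$$

and let $h_0$ attain the minimum. Scale invariance of $\mathcal H$ gives $h^\Lambda\ge mh$ on the ray through $\phi$, for every $h\in\mathcal H$. By Lemma 7 this holds on all of $\mathcal M$.

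The function $h_0^\Lambda-mh_0$ is therefore nonnegative, continuous and harmonic on $\mathcal M$, and it vanishes at $\phi$. By (6) it vanishes at every $\Lambda^k\phi$. Hence $h_0(\Lambda^k\phi)=m^k\Lambda^{kp}h_0(\phi)$ for all $k$, and (8) forces $m=1$. So $h^\Lambda\ge h$ on $\mathcal M$. The same argument with the maximum gives $h^\Lambda\le h$.

For each $h\in\mathcal H$, the set $\{z>0:h^z=h\text{ on }\mathcal M\}$ is a closed multiplicative group containing every $\Lambda_R$. It is not discrete, since $\Lambda_R<b_+^2$ and $\Lambda_R\to b_+^2$. So it equals $(0,\infty)$, and $h$ is $p$-homogeneous on $\mathcal M$. By Lemma 7, any two elements of $\mathcal H$ are proportional on $\mathcal M$.

**Step 2: convergence.** Let $h=\lim_kG_{s_k}\in\mathcal H$. We claim that

$$\liminf_{s\to0}G_s(\delta_0)\ge h(\delta_0).\tag{11}$$

Start the chain at $\delta_0$. Let $S$ be the first time at or after $\rho_A$ at which it lies in $U_\varepsilon$. By (A) and Proposition 6,
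$$\mathbb E[\|\mu_S\|^r;\rho_A<\infty]\le C_\varepsilon A^{r-p}.$$
So (9) gives $h(\delta_0)=\mathbb E[h(\mu_S);S<\infty]$.

In this expectation, the event $\|\mu_S\|>KA$ contributes at most $C_\varepsilon K^{p-r}$. The event $\|\mu_S\|<A/K$ contributes at most $C(A/K)^p\,\mathbb P(\rho_A<\infty)\le CK^{-p}$. Fix $K$ so that the two contributions total at most $\varepsilon$ for all $A>1$.

The convergence $G_{s_k}\to h$ is uniform on $\{z\phi:1/K\le z\le K\}$. By (7) and (8), we can fix $k$ such that

$$G_{s_k}\ge(1-C\varepsilon)h\quad\text{on }U_\varepsilon\cap\{1/K\le\|\mu\|\le K\},$$

with $C$ independent of $\varepsilon$. For $s<s_k$, take $A=s_k/s$. Then $G_s(\nu)=A^pG_{s_k}(\nu/A)$, and homogeneity of $h$ gives

$$G_s(\delta_0)\ge\mathbb E[G_s(\mu_S);S<\infty]\ge(1-C\varepsilon)(h(\delta_0)-\varepsilon).$$

This proves (11). So all elements of $\mathcal H$ agree at $\delta_0$, and hence on $\mathcal M$.

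We have shown that $u^{p-1}\mathbb E(W^\mu-u)_+\to h(\mu)>0$ for $\mu\in\mathcal M$. The monotone density theorem gives $u^p\,\mathbb P(W^\mu>u)\to(p-1)h(\mu)$. For general $\mu$, the even and odd parts give independent nonnegative summands with regularly varying tails, so their tail constants add. ∎

*Proof of Theorem 3.* We first show that $z\mapsto h(\mu+z\delta_x)$ is strictly convex on $(0,\infty)$ whenever $\mu\ge0$ and $\mu+\delta_x\in\mathcal M$. Let

$$\psi(z)=\int_0^\infty(z-w)_+\,w^pe^{-w}dw,$$

which is strictly convex on $[0,\infty)$. For $\nu\in\mathcal M$,

$$s^{-p}\,\mathbb E\psi(sW^\nu)=\int_0^\infty G_{s/w}(\nu)\,we^{-w}dw\longrightarrow h(\nu).$$

By (A) and (2), for large $K$ and small $s$ the event $\{1\le sW^x\le K,\ sW^\mu\le K\}$ has probability at least $cs^p$. Fix $z_1<z_2$. On this event, the midpoint convexity gap of $z\mapsto\psi(sW^\mu+zsW^x)$ between $z_1$ and $z_2$ is bounded below by a positive constant. Elsewhere the gap is nonnegative. Strict convexity of $h$ along this line follows.

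Now suppose $0<\beta'<\beta$ and $p(\beta')=p(\beta)$. Primes denote objects at $\beta'$, built from the same $\omega$. There is $z_0>0$ such that $\eta-\eta'$ has the sign of $\eta'-z_0$. If $F$ is strictly convex with right derivative $\dot F$, then

$$F(\eta)-F(\eta')\ge\dot F(\eta')(\eta-\eta')\ge\dot F(z_0)(\eta-\eta').$$

The first inequality is strict when $\eta\ne\eta'$. So $\mathbb EF(\eta)>\mathbb EF(\eta')$ for such $F$ of polynomial growth. Replace the weights at time $1$ one at a time, passing to the limit with (7). This gives

$$\mathbb E'_\mu h(\mu_1)<\mathbb E_\mu h(\mu_1)=h(\mu)\qquad(\mu\in\mathcal M).$$

Both $h$ and $h'$ are $p$-homogeneous. So Lemma 7 at $\beta'$ gives $h\ge mh'$ on $\mathcal M$, with $m=h(\phi')/h'(\phi')$. Then

$$h(\phi')>\mathbb E'_{\phi'}h(\mu_1)\ge m\,h'(\phi')=h(\phi'),$$

a contradiction. The second assertion follows from (A). ∎

## 5. The local factorization

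From now on $\beta_2\le\beta<\beta_c$, so $1+2/d<p\le2$. We repeatedly use that $\gamma_q\to\gamma_p>0$ as $q\uparrow p$.

For $v=(t,x)$, run the chain backwards in time: $\nu_0=\delta_x$ and $\nu_k=\eta_{t-k,\cdot}\,P\nu_{k-1}$. Set

$$Y_k(v)=\|\nu_k\|,\qquad Z_v=\lim_{k\to\infty}Y_k(v).$$

The field $Z$ is stationary, and $Z_{t,x}$ is $\mathcal F_{t-1}$-measurable. The family $(Z_{t,x})_x$ has the law of $(W^x)_x$. Also $Z_v=\langle\nu_k,Z_{t-k,\cdot}\rangle$ for each $k$.

Write $u_n^-(t,\cdot)=Pu_n(t-1,\cdot)$ and $\bar u_n=\mathbb Eu_n=\mathbb Eu_n^-$. For $0\le k<t$ put $\Xi_k(v)=\langle\nu_k,\bar u_n(t-k,\cdot)\rangle$. The next lemma is the quantitative form of Chatterjee's splitting.

**Lemma 8.** For admissible $q$ and $\ell\ge1$,

$$\mathbb E|Z_v-Y_\ell(v)|^q\le C\ell^{-\gamma_q}.\tag{12}$$

If also $\ell<t$, then

$$\mathbb E|u_n^-(v)-\Xi_\ell(v)|^q\le C\ell^{-\gamma_q},\tag{13}$$

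$$\mathbb E|u_n^-(v)-\bar u_n(v)Z_v|^q\le C\ell^{-\gamma_q}+C(\ell/\sqrt n)^q.\tag{14}$$

*Proof.* We have $\Xi_{t-1}=u_n^-(v)$ and

$$\Xi_k-\Xi_{k-1}=\sum_y(\eta_{t-k,y}-1)\,P\nu_{k-1}(y)\,\bar u_n(t-k,y).$$

The summands are martingale differences when the environment is revealed backwards. Since $\bar u_n$ is bounded, (4) and (C) give (13). The same argument with $\bar u_n\equiv1$ gives (12).

Since $u_0$ is Lipschitz, $|\Xi_\ell-\bar u_n(v)Y_\ell|\le C\ell n^{-1/2}Y_\ell$. Combining this with (12) and (13) gives (14). ∎

For a random variable $X$, write $[\![X]\!]=\mathbb E[X^2\wedge1]$. Note that $[\![X]\!]\le\mathbb E|X|^q$. If $(y_v)$ is a finite family with $y_{t,x}$ measurable with respect to $\mathcal F_{t-1}$, then

$$\Big[\!\!\Big[\sum_v(\eta_v-1)y_v\Big]\!\!\Big]\le(1+\chi)\sum_v[\![y_v]\!].\tag{15}$$

To see this, use a union bound for the event that some $|y_v|>1$, and compute the variance of the sum with $y_v\mathbf 1\{|y_v|\le1\}$ in place of $y_v$.

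If $p<2$ and $\mathbb P(|y|>u)\le Cu^{-p}$, then $[\![\theta y]\!]\le C|\theta|^p$ for all real $\theta$.

## 6. The contribution of one cell

In this section $p<2$. Let $a\to\infty$, and let $H=H(a)$ be an integer with $H\asymp a^{1/(4d)}$. Put $L=H^2$. With intervals understood as sets of integers, define

$$Q=(0,H]\times(0,L]^d,\qquad B=(H,L-H]^d,\qquad\pi=|Q|\,a^{-p}.$$

Then $|Q|=o(a)$ and $\pi\to0$. Start the chain at $\mu_0=\mathbf 1_B$ and set

$$y_{t,x}=P\mu_{t-1}(x),\qquad M=\|\mu_H\|-|B|=\sum_{v\in Q}(\eta_v-1)y_v.$$

The variable $M$ is centred, depends only on the environment in $Q$, and satisfies $M\ge-|B|$.

Since $y_{t,x}\le Y_{t-1}(t,x)$, we have $\mathbb P(y_v>u)\le Cu^{-p}$. Hence (15) gives

$$\mathbb P(|M|>u)\le C|Q|u^{-p}\qquad(u>0).\tag{16}$$

Call $(t,x)\in Q$ *good* if $t>\sqrt H+1$ and $x\in(2H,L-2H]^d$. The proportion of good sites tends to $1$. At a good site $y_v=Y_{t-1}(v)$. So by (12), for an admissible $q$ close enough to $p$,

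$$a^{-q}\,\mathbb E|y_v-Z_v|^q\le Ca^{-q}H^{-\gamma_q/2}=o(a^{-p}).\tag{17}$$

Fix such a $q$.

Order sites lexicographically by $\prec$, with time first. Let $\mathcal E=\{v\in Q:y_v>a\}$. Let $D_m$ be the number of $v\in\mathcal E$ for which some $w\in\mathcal E$ satisfies $w\prec v$ and $|w-v|>m$. The second part of the next lemma is an anti-clustering condition in the sense of Davis and Hsing [DH].

**Lemma 9.** We have $\mathbb P(M>a/4)\ge c\pi$ for large $a$, and

$$\lim_{m\to\infty}\limsup_{a\to\infty}\pi^{-1}\,\mathbb ED_m=0.$$

*Proof.* **Two preliminary bounds.** Let $u\ge2|B|$ and $\rho=\inf\{t:\|\mu_t\|\ge u\}$. Then

$$\mathbb E[\|\mu_\rho\|^2;\rho\le H]\le4\,\mathbb E(\|\mu_{\rho\wedge H}\|-\|\mu_0\|)^2\le4\chi\sum_{v\in Q}\mathbb E[y_v^2;y_v\le u]\le C|Q|u^{2-p}.$$

Since $\|\mu_\rho\|\ge u$, it follows that

$$\mathbb E[\|\mu_\rho\|^r;\rho\le H]\le C|Q|u^{r-p}\qquad(0\le r\le2).\tag{18}$$

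The same bound holds for each of the two parity parts of the chain.

Next, let $S$ be a stopping time and $K\ge1$. By (3), and by (18) with $r=0$,

$$\mathbb E\,\#\{(t,x)\in\mathcal E:t>S\}\le C\,\mathbb E[(\|\mu_S\|/a)^q;S<H]\le CK^q\,\mathbb P(S<H)+CK^{q-p}\pi.\tag{19}$$

**The lower bound.** By (A) and (17), $\mathbb E|\mathcal E|\ge c\pi$. Let $S+1$ be the first time at which $\mathcal E$ has a point. Then $S$ is a stopping time, and (19) with $K$ large gives $\mathbb P(S<H)\ge c\pi$.

On $\{S<H\}$ we have $\|\mu_S\|>a$. Given $\mathcal F_S$, the ratio $\|\mu_H\|/\|\mu_S\|$ has mean $1$ and bounded $q$th moment. So it exceeds $1/2$ with probability at least $c$. Since $|B|=o(a)$, the first claim follows.

**Anti-clustering.** Apply (19) with $S+1$ the first time by which the points of $\mathcal E$ have diameter greater than $m$. This reduces the second claim to

$$\lim_{m\to\infty}\limsup_{a\to\infty}\pi^{-1}\,\mathbb P(\operatorname{diam}\mathcal E>m)=0.\tag{20}$$

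The two parity parts are independent and have disjoint supports. By (18), both contribute to $\mathcal E$ with probability $O(\pi^2)$. So it suffices to treat one part, which takes values in $\mathcal M$.

Take $\rho$ as above with $u=a/K$. If $\mathcal E\ne\emptyset$, then $\rho\le H$. Let $S$ be the first time at or after $\rho$ at which the chain lies in $U_\varepsilon$, continuing the chain past $H$ if necessary. When $S<\infty$, there are an $\mathcal F_S$-measurable site $z$ and vector $e\ge0$ with

$$\mu_S\le\|\mu_S\|\,\phi(\cdot-z)+e,\qquad\|e\|\le\varepsilon\|\mu_S\|.$$

By linearity, $\operatorname{diam}\mathcal E>m$ implies $\rho\le H$ together with one of the following three events.

1. We have $\sup_{\rho\le t\le S}\|\mu_t\|>a$. Use Proposition 6, with $r\le2$ without loss of generality, and (18). The probability is at most $C_\varepsilon K^{p-r}\pi$.

2. We have $S<\infty$, and the evolution of $e$ reaches mass $a/2$. By (2), (8) and (18), the probability is at most
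$$C\varepsilon^pa^{-p}\,\mathbb E[h(\mu_S);\rho\le H,S<\infty]\le C\varepsilon^pa^{-p}\,\mathbb E[h(\mu_\rho);\rho\le H]\le C\varepsilon^p\pi.$$
Here $C$ does not depend on $\varepsilon$ or $K$.

3. We have $S<\infty$ and $\|\mu_S\|\le a$, and the evolution of $\|\mu_S\|\phi(\cdot-z)$ contributes more than $a/2$ to some $y_v$ with $|v-(S,z)|>m/2$. Given $\mathcal F_S$, this has probability at most
$$\delta_m=2^q\sum_{t\ge1,\ |(t,x)|>m/2}\mathbb E_\phi\big[(P\mu_{t-1}(x))^q\big].$$
By (3), $\delta_m\to0$. By (18), the total probability is at most $CK^p\delta_m\pi$.

Let $a\to\infty$, then $m\to\infty$, then $K\to\infty$, and finally $\varepsilon\to0$. This proves (20). ∎

**Lemma 10.** Let $\mathbf Z=(W^x)_{x\in I}$ with $I$ finite. Then $a^p\,\mathbb EF(\mathbf Z/a)$ converges as $a\to\infty$, for every bounded continuous $F$ on $\mathbb R_+^I$ that vanishes near $0$.

*Proof.* The measures $\Pi_a=a^p\,\mathbb P(\mathbf Z/a\in\cdot)$ satisfy $\Pi_a(\|z\|>s)\le Cs^{-p}$. So they are relatively compact for convergence against such functions. Let $\Pi$ be a limit point on $\mathbb R_+^I\setminus\{0\}$.

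Since $1<p<2$, the same bound lets us pass to the limit in

$$\int\big(e^{-\langle\mu,z\rangle}-1+\langle\mu,z\rangle\big)\,\Pi_a(dz),\qquad\mu\in\mathbb R_+^I.$$

By Theorem 1, the limit does not depend on the subsequence. Taking a second difference in $\mu$ in the direction $(1,\dots,1)$ gives the Laplace transform of the finite measure $(1-e^{-\|z\|})^2\,\Pi(dz)$. So $\Pi$ is unique. ∎

**Proposition 11.** There is $\sigma\in(0,\infty)$, independent of the choice of $H(a)$, such that

$$\pi^{-1}\big(\mathbb Ee^{i\theta M/a}-1\big)\to\Psi(\theta)$$

locally uniformly in $\theta$. The left side is bounded in absolute value by $C|\theta|^p$.

*Proof.* The bound follows from (16) and $\mathbb EM=0$. We first prove convergence at $\theta=1$.

**Truncation.** Put $\xi_v=(\eta_v-1)(y_v/a-\varepsilon)_+$ and $X=\sum_{v\in Q}\xi_v$. The remainder

$$X'=M/a-X=\sum_{v\in Q}(\eta_v-1)\big((y_v/a)\wedge\varepsilon\big)$$

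is centred, with $\mathbb EX'^2\le C\varepsilon^{2-p}\pi$. By (15), $[\![X]\!]\le C\pi$ uniformly in $\varepsilon\in(0,1)$. Hence, by Cauchy–Schwarz,

$$|\mathbb Ee^{iM/a}-\mathbb Ee^{iX}|\le\mathbb E|(e^{iX}-1)X'|+\mathbb EX'^2\le C\varepsilon^{1-p/2}\pi.$$

**Localization.** We telescope, in the spirit of [BJMW]:

$$e^{iX}-1=\sum_{v\in Q}(e^{i\xi_v}-1)\exp\Big(i\sum_{w\in Q,\ w\prec v}\xi_w\Big).$$

Let $\Gamma_v$ be the summand with its inner sum restricted to $|w-v|\le m$. This restriction changes the total by at most $4D_m$, with $D_m$ taken at level $\varepsilon a$. Lemma 9 applies at that level.

Each term satisfies $\mathbb E|\Gamma_v|\le2\,\mathbb P(y_v>\varepsilon a)\le C_\varepsilon a^{-p}$. So, at a cost $o(\pi)$, we may keep only those $v$ whose $m$-neighbourhood consists of good sites.

Let $\Gamma^Z_v$ be $\Gamma_v$ with $Z$ in place of $y$. Both vanish outside $\{y_v\vee Z_v>\varepsilon a\}$, an event of probability $O(a^{-p})$. By Cauchy–Schwarz and (17), $\mathbb E|\Gamma_v-\Gamma_v^Z|=o(a^{-p})$. By stationarity, $\mathbb E\Gamma_v^Z$ does not depend on $v$.

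For $v=(t,x)$, let $\mathbf Z=(Z_{t-m,y})_{|y-x|\le2m}$. Condition on the weights at times $t-m,\dots,t$, which are independent of $\mathbf Z$. Then $\Gamma_v^Z$ is a continuous function of $\mathbf Z/a$, bounded by $2$, which vanishes when $\|\mathbf Z\|/a\le\varepsilon/Y_m(v)$. Since $\mathbb EY_m(v)^p<\infty$, Lemma 10 and dominated convergence show that $a^p\,\mathbb E\Gamma_v^Z$ has a limit $\Gamma(\varepsilon,m)$. This limit does not involve $H$.

Altogether,

$$\limsup_{m\to\infty}\limsup_{a\to\infty}\big|\pi^{-1}(\mathbb Ee^{iM/a}-1)-\Gamma(\varepsilon,m)\big|\le C\varepsilon^{1-p/2}.$$

Therefore $\pi^{-1}(\mathbb Ee^{iM/a}-1)$ converges to a number $\Psi_1$ that does not depend on the choice of $H$.

**Identification.** Replacing $a$ by $a/\theta$, with the same $H$, gives the limit $\theta^p\Psi_1$ for $\theta>0$. This also applies along any sequence $\theta_a\to\theta>0$. Together with conjugation and the bound $C|\theta|^p$, it gives locally uniform convergence on $\mathbb R$.

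So the sum of $\lfloor1/\pi\rfloor$ independent copies of $M/a$ converges to a strictly $p$-stable law, possibly degenerate. By the convergence criterion for triangular arrays [GK], its Lévy measure is the limit of $\pi^{-1}\mathbb P(M/a\in\cdot)$ away from $0$. This measure vanishes on $(-\infty,0)$, because $M/a\ge-o(1)$. It is nonzero by Lemma 9. Hence it equals $\sigma pz^{-p-1}dz$ on $(0,\infty)$, with $\sigma>0$. A strictly stable law of index $p>1$ is centred, so its exponent is $\Psi$. ∎

## 7. Fluctuations of the partition function

Call a sequence of finitely supported functions $\varphi_n$ on $\mathbb Z\times\mathbb Z^d$ *regular with limit $\varphi$* if:

* $|\varphi_n(t,x)|\le Ce^{-|x|/\sqrt n}\,\mathbf 1\{1\le t\le Cn\}$;
* for almost every $(s,y)$, we have $\varphi_n(t_n,x_n)\to\varphi(s,y)$ whenever $(t_n/n,x_n/\sqrt n)\to(s,y)$.

**Proposition 12.** For such a sequence,
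$$a_n^{-1}\sum_v\varphi_n(v)(\eta_v-1)Z_v\ \Longrightarrow\ \int\varphi\,d\mathcal L.$$

*Proof for $p<2$.* Take $a=a_n$ in Section 6. Since $a_n\le n^{d/2}$, we have $L=O(n^{1/4})$. Tile space-time by translates $Q_j$ of $Q$, and choose $v_j\in Q_j$. Define $y_v$ and $M_j$ in each cell by translation. The $M_j$ are i.i.d.

Compare the sum in the statement with $a_n^{-1}\sum_j\varphi_n(v_j)M_j$. By (15), the $[\![\cdot]\!]$ of the difference is at most

$$\frac CN\sum_j\sum_{v\in Q_j}|\varphi_n(v)-\varphi_n(v_j)|^p+C\sum_j\sum_{v\in Q_j}[\![\varphi_n(v_j)(Z_v-y_v)/a_n]\!].$$

The first term tends to $0$ by dominated convergence. In the second, a good site contributes $|\varphi_n(v_j)|^q\,o(1/N)$ by (17). Any other site contributes at most $C|\varphi_n(v_j)|^p/N$, and these sites form a vanishing fraction of each cell. So the difference tends to $0$ in probability.

Finally $\pi=|Q|/N$ is the rescaled volume of a cell. Proposition 11 therefore gives

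$$\prod_j\mathbb Ee^{i\theta\varphi_n(v_j)M_j/a_n}\to\exp\iint\Psi(\theta\varphi).$$

*Proof for $p=2$.* By Theorem 1, $\mathbb E(W\wedge u)^2\sim2c_*\log u$. Replacing $Z_v$ by $Z_v\wedge\sqrt N$ changes the sum in $L^1$ by at most

$$CNa_n^{-1}\,\mathbb E(W-\sqrt N)_+=O\big((\log N)^{-1/2}\big).$$

The new summands are martingale differences for the order $\prec$. Their fourth moments sum to $O((\log N)^{-2})$. By the martingale central limit theorem, it suffices to show that

$$a_n^{-2}\sum_v\varphi_n(v)^2(Z_v\wedge\sqrt N)^2\to c_*\iint\varphi^2\quad\text{in probability}.\tag{21}$$

Lower the truncation level to $b=N^{1/2-\varepsilon}$. This changes the left side by $O(\varepsilon)$ in $L^1$.

Let $\ell=\lfloor N^{\varepsilon/(d+1)}\rfloor$. By (12), for $q$ close to $2$,

$$\mathbb E|Z_v\wedge b-Y_\ell(v)\wedge b|^2\le Cb^{2-q}\ell^{-\gamma_q}\to0.$$

So we may replace $Z_v$ by $Y_\ell(v)$. The resulting summands have dependence range $O(\ell)$, and $\mathbb E(Y_\ell\wedge b)^4\le Cb^2$. The variance of their normalized sum is thus at most $Ca_n^{-4}N\ell^{d+1}b^2\le CN^{-\varepsilon}$. Its mean tends to $(1-2\varepsilon)c_*\iint\varphi^2$. Letting $\varepsilon\to0$ proves (21). ∎

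*Proof of Theorem 2, first assertion.* We allow slightly more general test functions, for use in Section 8. Let $T_n/n\to t$. Let $f_n$ be finitely supported, with

$$|f_n(x)|\le Ce^{-|x|/\sqrt n},\qquad\sup_x|f_n(x)-f(x/\sqrt n)|\to0.\tag{22}$$

Duhamel's formula gives

$$\langle f_n,(u_n-\bar u_n)(T_n,\cdot)\rangle=\sum_{s=1}^{T_n}\sum_yP^{T_n-s}f_n(y)\,(\eta_{s,y}-1)\,u_n^-(s,y).$$

Also $|P^{T_n-s}f_n(y)|\le Ce^{-|y|/\sqrt n}$.

Replace $u_n^-$ by $\bar u_nZ$ in this sum. With $\ell=\lfloor n^{1/4}\rfloor$, use (14) for $s>\ell$ and the boundedness of $q$th moments for $s\le\ell$. By (4), the error has $q$th moment at most $C_qNn^{-c}$, where $c>0$ stays fixed as $q\uparrow p$. Since $a_n^q\ge N^{q/p}$, this is $o(a_n^q)$ for $q$ close to $p$. Thus

$$a_n^{-1}\langle f_n,(u_n-\bar u_n)(T_n,\cdot)\rangle=a_n^{-1}\sum_v\varphi_n(v)(\eta_v-1)Z_v+o_{\mathbb P}(1),\tag{23}$$

where $\varphi_n(s,y)=\mathbf 1\{1\le s\le T_n\}\,P^{T_n-s}f_n(y)\,\bar u_n(s,y)$.

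By the central limit theorem for the walk, $\varphi_n$ is regular with limit $\mathbf 1\{0<s<t\}\,\mathcal P_{t-s}f(y)\,\bar u(s,y)$. Linear combinations of regular sequences are regular. So Proposition 12 and the Cramér–Wold device give joint convergence. ∎

## 8. Fluctuations of the logarithm

We need negative moments. These are proved in [JN] under a concentration hypothesis. We remove that hypothesis by combining the convexity argument used in [C] with Marton's coupling [M].

**Lemma 13.** For every $k>0$, $\ \sup_t\mathbb EW_t^{-k}<\infty$.

*Proof.* Choose $c_0>0$ with $\mathbb P(W_t\ge c_0)\ge1/2$ for all $t$. Fix $t$ and $s>0$, and suppose $\mathbb P(W_t\le c_0e^{-s})=e^{-I}>0$. We bound $I$ from below.

The function $\log W_t$ is convex in finitely many variables $\omega_v$. Its partial derivatives are $\beta g_v$, where

$$g_v=\eta_vX_v/W_t\in[0,1],\qquad X_v=\partial W_t/\partial\eta_v.$$

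The variable $X_v$ does not depend on $\omega_v$. It is the product of a point-to-point partition function ending at $v$ and an independent partition function starting at $v$. So (3) gives
$$\sum_v\mathbb E(X_v\wedge1)^2\le\sum_v\mathbb EX_v^q\le C.$$

Sample $\omega'$ from $\mathbb P(\,\cdot\mid W_t\le c_0e^{-s})$, one coordinate at a time. Let $\varrho_v$ be the conditional density of $\omega'_v$ with respect to the one-site law $\mathsf m$. Put

$$I_v=\int(\varrho_v\log\varrho_v-\varrho_v+1)\,d\mathsf m.$$

The chain rule for relative entropy gives $\sum_v\mathbb EI_v=I$.

At each step, couple $\omega'_v$ maximally with a variable $\omega_v$ whose law, given the past of both sequences, is $\mathsf m$. Then $\omega$ is i.i.d. Given that past, $X_v(\omega)$ is independent of $(\omega_v,\omega_v')$. On $\{\omega_v\ne\omega'_v\}$, the two variables have sub-probability densities $(1-\varrho_v)_+$ and $(\varrho_v-1)_+$ respectively.

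Fix $K$ and let $O_v=\{z:\log\varrho_v(z)>K|z|+1\}$. On $\{W_t(\omega)\ge c_0\}$, convexity gives $s\le\beta\sum_vg_v|\omega_v-\omega'_v|$. On this event we also have $g_v\le(1+\eta_v/c_0)(X_v\wedge1)$, so

$$g_v|\omega_v-\omega'_v|\le|\omega_v'|\mathbf 1_{O_v}(\omega'_v)+(X_v\wedge1)\Big[(1+\eta_v/c_0)^2+\omega_v^2+\omega_v'^{\,2}\mathbf 1_{O_v^c}(\omega'_v)\Big]\mathbf 1\{\omega_v\ne\omega'_v\}.$$

The first term has conditional mean at most $K^{-1}\int_{O_v}\varrho_v(\log\varrho_v-1)\,d\mathsf m\le I_v/K$.

The bracket times its indicator has conditional mean at most

$$\int_{O_v^c}\Big[(1+e^{\beta z-\lambda(\beta)}/c_0)^2+z^2\Big]\,|\varrho_v(z)-1|\,\mathsf m(dz)\le C_K\sqrt{I_v}.$$

Here we used Cauchy–Schwarz, the inequality $(\varrho-1)^2\le2(1\vee\varrho)(\varrho\log\varrho-\varrho+1)$, and the bound $\varrho_v(z)\le e^{K|z|+1}$ off $O_v$.

Summing over $v$ and using Cauchy–Schwarz again gives $s/2\le\beta I/K+C_K\sqrt I$. Hence $I\ge Ks/(4\beta)-C_K'$, uniformly in $t$. Since $K$ is arbitrary, the lemma follows. ∎

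*Proof of Theorem 2, second assertion.* We factor out the recent environment and linearize the logarithm, as in [C, CSZ, JN]. Fix $0<\delta<1-1/p$. Set

$$T=\lfloor nt\rfloor,\qquad\ell=\lfloor n^{1-\delta}\rfloor,\qquad T'=T-\ell,\qquad f_n(x)=f(x/\sqrt n),$$

and let $F=\sum_xf_n(x)\log u_n(T,x)$. Since $u_0$ is bounded below, Lemma 13 bounds all negative moments of $u_n(T,x)$.

**Step 1: the last $\ell$ layers are negligible.** Define $\tilde F$ like $F$, with $\log(\,\cdot\vee n^{-\delta/4})$ in place of $\log$. The negative moments give $\mathbb E|F-\tilde F|\to0$.

Resampling $\eta_v$ to $\eta_v'$, at $v=(s,y)$ with $T'<s\le T$, changes $\tilde F$ by at most

$$n^{\delta/4}\,|\eta_v-\eta'_v|\;u_n^-(v)\;\Theta_v.$$

Here $\Theta_v$ is the partition function from $v$ to time $T$ with terminal weight $|f_n|$. The three random factors are independent.

We have $\mathbb E\Theta_v\le Ce^{-|y|/\sqrt n}$, and the moments of $\Theta_v$ of order below $p$ are bounded. Interpolation gives $\sum_y\mathbb E\Theta_{s,y}^q\le Cn^{d/2}$.

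Apply (4) to the Doob martingale that reveals these sites one at a time. For $q$ close to $p$,

$$\mathbb E\big|\tilde F-\mathbb E[\tilde F\mid\mathcal F_{T'}]\big|^q\le Cn^{q\delta/4}\,\ell\,n^{d/2}\le CNn^{-\delta/2}=o(a_n^q).$$

Hence $F-\mathbb E[F\mid\mathcal F_{T'}]=o_{\mathbb P}(a_n)$.

**Step 2: linearization.** Let $w(y,x)$ be the propagator of (1) from time $T'$ to time $T$. It is independent of $\mathcal F_{T'}$. Put

$$\tilde u(x)=\sum_yw(y,x)\,\bar u_n(T',y),\qquad R_x=\frac{u_n(T,x)}{\tilde u(x)}-1.$$

Then $\tilde u(x)=\eta_{T,x}\,\Xi_{\ell-1}(T,x)$. For admissible $q$,

$$|\log(1+R_x)-R_x|\le C\,|u_n(T,x)-\tilde u(x)|^q\cdot\tilde u(x)^{-q}\big(1+|\log u_n(T,x)|+|\log\tilde u(x)|\big).$$

By Lemma 13, the factor after the dot has bounded moments of all orders. Use Hölder's inequality, and (13) with an exponent in $(q,p)$. Taking $q$ close to $p$ gives, for any $\varepsilon>0$,

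$$\mathbb E|\log(1+R_x)-R_x|\le C_\varepsilon\ell^{-\gamma_p+\varepsilon}.$$

We have $a_n\ge n^{d/2-\gamma_p/p}$ and $1-\delta>1/p$. So for small $\varepsilon$, these errors sum to $o(a_n)$ over the support of $f_n$.

Since $\log\tilde u(x)$ is independent of $\mathcal F_{T'}$, Step 1 now gives

$$F-\mathbb EF=\langle\hat f_n,(u_n-\bar u_n)(T',\cdot)\rangle+o_{\mathbb P}(a_n),\qquad\hat f_n(y)=\sum_xf_n(x)\,\mathbb E\frac{w(y,x)}{\tilde u(x)}.\tag{24}$$

**Step 3: the effective test function.** Let $\zeta(y,x)=w(y,x)/\sum_{y'}w(y',x)$. Then $k_n(y-x)=\mathbb E\zeta(y,x)$ is a probability kernel. Since $\zeta\le\zeta^{1/2}$, Cauchy–Schwarz and Lemma 13 give

$$k_n(z)\le CP^\ell(0,z)^{1/2}\le Ce^{-c|z|^2/\ell}.$$

Splitting the sums at $|z|=n^{1/2-\delta/4}$, we obtain

$$\sum_zk_n(z)e^{|z|/\sqrt n}\le C,\qquad\sum_zk_n(z)\frac{|z|}{\sqrt n}\to0.\tag{25}$$

The function $\bar u_n(T',\cdot)$ is bounded below and has Lipschitz constant $O(n^{-1/2})$. Hence $\mathbb E[w(y,x)/\tilde u(x)]\le Ck_n(y-x)$, and

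$$\Big|\mathbb E\frac{w(y,x)}{\tilde u(x)}-\frac{k_n(y-x)}{\bar u_n(T',x)}\Big|\le C\,\mathbb E\Big[\zeta(y,x)\sum_{y'}\zeta(y',x)\frac{|y'-x|}{\sqrt n}\Big].$$

The right side depends only on $y-x$. Its sum over $x$ therefore equals its sum over $y$, which tends to $0$ by (25). It follows that $\hat f_n$ satisfies (22) with limit $f/\bar u(t,\cdot)$.

Apply (23) to the main term of (24) and to $\mathcal X_n(t,f/\bar u(t,\cdot))$. The two regular sequences have the same limit, so their difference is regular with limit $0$. By Proposition 12, $\mathcal K_n(t,f)-\mathcal X_n(t,f/\bar u(t,\cdot))\to0$ in probability. ∎
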